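\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath, amsthm, amssymb, enumerate, hyperref}
\usepackage[paper=a4paper, text={138mm,208mm},centering]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{definition}[equation]{Definition}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\g{\mathfrak g}
\def\m{\mathfrak m}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\fr{\mathfrak r}
\def\fj{\mathfrak j}
\def\GG{\mathcal G}
\def\HH{\mathcal H}
\def\DD{\mathcal D}
\def\FF{\mathcal F}
\def\OO{\mathcal O}
\def\p{\partial}
\def\a{\alpha}
\def\b{\beta}
\def\L{\Lambda}
\def\ll{\langle}
\def\rr{\rangle}
\def\wh{\widehat}
\def\wt{\widetilde}
\def\ol{\overline}
\def\sm{\smallsetminus}
\DeclareMathOperator\Ad{Ad}
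\DeclareMathOperator\End{End}

\begin{document}

\title[String links of infinite order]{String links of infinite order in every term of the solvable filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on two or more strands, the string links that bound gropes of every height form a subgroup of infinite rank in the topological concordance group. In particular, the intersection of the Cochran--Orr--Teichner solvable filtration contains elements of infinite order. These pass every test for solvability that comes from higher order Blanchfield pairings or von Neumann signatures. We detect them using twisted cohomology in characteristic five, building on the recent counterexample to the disc embedding conjecture.
\end{abstract}
\maketitle

\section{Introduction}

Let $\mathcal C(m)$ be the group of pure $m$-strand string links modulo locally flat concordance, and write $\wh\sigma\subset S^3$ for the closure of a string link $\sigma$. The \emph{solvable filtration} of Cochran, Orr and Teichner \cite{COT}, studied for links by Harvey \cite{Har}, consists of the subgroups $\FF_n(m)$ of string links with $n$-solvable closure. Put
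\[\FF_\infty(m):=\bigcap_n \FF_n(m).\]
A link that bounds disjoint symmetric gropes of height $n+2$ in $D^4$ is $n$-solvable \cite[Theorem~8.11]{COT}, \cite{Har}. So $\FF_\infty(m)$ contains the string links whose closures bound gropes of every height. These form a subgroup, because the closure of a product arises from the split union of the closures by banding corresponding components together.

The finite stages of the filtration have been studied with twisted Blanchfield pairings over noncommutative rings, for which \cite{Pow} provides a systematic framework. Combined with von Neumann signatures, such pairings show that every quotient $\FF_n/\FF_{n.5}$ has infinite rank \cite{CHL,Har}. The group $\FF_\infty(m)$ consists of what all these obstructions miss, and a basic question is whether it is trivial. We show that for $m\geq 2$ it is very large.

\begin{theorem}\label{thm:main}
Let $m\ge2$. There are $m$-strand string links $J_1,J_2,\dots$ with the following properties.
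\begin{enumerate}[(a)]
\item Each closure $\wh{J_i}$ bounds disjoint gropes of every height in $D^4$.
\item If a word in the $J_i^{\pm1}$ has topologically slice closure, then the exponent sum of every $J_i$ in the word is zero. Thus each $J_i$ has infinite order, and the $J_i$ generate a subgroup of $\FF_\infty(m)$ with abelianisation $\Z^\infty$.
\item No two of the links $\wh{J_i}$ are topologically concordant.
\end{enumerate}
\end{theorem}

We will deduce this in Section~\ref{sec:two} from a statement about one string link with many strands.

\begin{theorem}\label{thm:J}
There is a string link $J$, whose closure has slice components and bounds disjoint gropes of every height, such that for no $L\neq0$ is the closure of $J^L$ topologically slice in a $\Z/5$-homology $4$-ball.
\end{theorem}

The closest earlier work is the disproof of the disc embedding conjecture for free groups by OpenAI \cite{OA1,OA2}; for amenable groups the conjecture holds \cite{Kru}. Those two papers rule out one particular system of discs, in a $4$-manifold with the homotopy type of a graph. We take their strategy from them. It consists of imposing conjugated commutator relations on both sides of a system of walls, attaching to each wall a potential whose gradient gives the relations, correcting two formal graphs by Newton's method, and pairing the classes of these graphs in a de Rham complex truncated by $p$th powers. We prove the versions of these steps that we need, and use no theorem from \cite{OA1,OA2}.

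There are three obstacles between that strategy and Theorem~\ref{thm:J}.

First, the exterior of a set of slice discs need not map to a graph in a suitable way, so there may be no walls. We find walls in long pieces of an infinite cyclic cover of a finite cover, using Kielak's work on Novikov rings \cite{Kie,Fis}.

Second, closing off these pieces creates second homology, so the obstruction must be quantitative. This calls for a prime that is fixed in advance, whereas the prime in \cite{OA1,OA2} depends on the hypothetical discs. We replace $\mathfrak{sl}_2(\mathbb C)$ by a Hamiltonian Lie algebra in characteristic five. It has a derivation that rescales its invariant form, and this makes the potential a twisted cup product. The outcome is a linear lower bound for the second Betti number, Theorem~\ref{thm:linear}.

Third, in $J^L$ the relations from different copies of $J$ are multiplied together and might cancel, as they do in $JJ^{-1}$. Lemma~\ref{lem:six} excludes this by comparing relations of degrees three and six. This is the source of the infinite order.

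\begin{remark}
We do not decide whether $\FF_\infty(1)$ is trivial. Our argument uses the fact that the covers of a slice disc exterior associated with finite $p$-groups have no second homology. For a knot these covers are cyclic, and they do not see the free groups that we need. We also do not know whether the $J_i$ commute.
\end{remark}

The paper is organised as follows. Section~\ref{sec:J} constructs $J$. Section~\ref{sec:pot} defines the potential of a $3$-manifold. Section~\ref{sec:alg} is purely algebraic and contains the obstruction. Section~\ref{sec:walls} combines these to prove the linear bound. Theorem~\ref{thm:J} is proved in Section~\ref{sec:covers}, and Theorem~\ref{thm:main} in Section~\ref{sec:two}.

\subsection*{Conventions.} Manifolds are oriented and topological, and submanifolds are locally flat. We use topological transversality \cite[Chapter~9]{FQ}. Throughout, $p=5$ and $k$ is an algebraic closure of $\Z/p$. Homology has coefficients in $k$ unless others are shown. We write $x^u=uxu^{-1}$.

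\section{The string link $J$}\label{sec:J}

\subsection{Construction}

Divide $D^2$ by a diameter into a left and a right half. Mark ten points on the diameter, cutting it into eleven arcs. In each half, mark six disjoint sets $U_1,\dots,U_6$, each of $23^2$ points. The vertical strands in $D^2\times[0,1]$ over these two kinds of points are the \emph{dividing strands} and the \emph{conjugating strands}.

The product of each arc $e$ with $[0,1]$ is a \emph{wall}. Add an unknotted tube to each wall, inside a small ball $B_e$ that misses the strands. The tube gives curves $\a_e,\b_e$ on the wall that meet once, where $\b_e$ bounds a disc on the left and $\a_e$ bounds a disc on the right. The region to the left of the walls, with its conjugating strands removed, has free fundamental group. After fixing basing paths, a basis consists of the $\a_e$ and the meridians $u\in\bigcup U_i$. The same holds on the right, with $\b_e$ in place of $\a_e$.

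For $d\in\{3,6\}$, for all arcs $e_1<\dots<e_d$, and for all $u_i\in U_i$, consider the word
\begin{equation}\label{eq:word}
w=\big[\a_{e_1}^{u_1},\big[\a_{e_2}^{u_2},\dots[\a_{e_{d-1}}^{u_{d-1}},\a_{e_d}^{u_d}]\dots\big]\big].
\end{equation}
We realise it by a knot in the left region. For each letter, take a separate zero framed parallel copy of $\a_e$, pushed to the left. Given two disjoint framed knots and an arc joining them, push a finger of one along the arc until it touches the other. Thicken the resulting wedge to a punctured torus whose bands follow the framings. The boundary of the torus is a framed knot that represents the commutator. Apply this operation from the innermost bracket outwards, with arcs that follow the conjugating elements. Different words are realised in neighbourhoods of disjoint graphs.

For each word, add a vertical strand near the left boundary of $D^2$, and band it to the knot along the basing path. Do the same on the right with the $\b_e$. We call these the \emph{relation strands}. The string link $J$ consists of all the dividing, conjugating and relation strands.

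\begin{lemma}\label{lem:gropes}
Each component of $\wh J$ is slice, and $\wh J$ bounds disjoint gropes of every height.
\end{lemma}

\begin{proof}
Place the punctured tori at successive depths in a collar $S^3\times[0,1]$, with the outermost bracket first. Each relation component then bounds a framed grope body, whose tips are copies of the $\a_e$ or $\b_e$ at depth $1$. Cap the tips by parallel discs in $B_e\times[1,2]$. The caps miss all the bodies, and two caps meet only if one is of type $\a_e$ and the other of type $\b_e$. The remaining components form an unlink, which we extend vertically to depth $2$ and then cap by discs.

The caps of any one grope are disjoint and embedded. Surgery on the first stage along its cap therefore gives a slice disc for that component. When $d=6$, surger the third stage along its cap. We now have a properly immersed union of capped gropes of height $1.5$. By grope height raising \cite[\S2.7]{FQ}, \cite[Appendix]{KQ}, a neighbourhood of this union contains capped gropes of any height with the same boundary. Their bodies are disjoint and embedded.
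\end{proof}

\subsection{Powers of $J$}\label{sec:powers}

Fix $L\ge2$. Let $\GG$ be the graph with one left vertex, one right vertex, and eleven edges joining them. Let $\nu\GG$ be its $4$-dimensional thickening. Zero surgery on the dividing components of the closure of $J^L$ gives $\p\nu\GG$.

The $e$th wall closes up to a surface $\Sigma_e\subset\p\nu\GG$ of genus $L$, which is the belt sphere of the edge $e$ with $L$ tubes added. It has a symplectic basis $\a_{e,j},\b_{e,j}$, for $1\le j\le L$. The other components of the closure are curves in $\p\nu\GG$ that miss the $\Sigma_e$. The relation curve associated with \eqref{eq:word} represents
\begin{equation}\label{eq:product}
w_1w_2\cdots w_L,
\end{equation}
where $w_j$ is obtained from $w$ by writing $\a_{e,j}$ for $\a_e$, or $\b_{e,j}$ for $\b_e$ on the right.

\section{Potentials from twisted cohomology}\label{sec:pot}

\subsection{The coefficients}

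A \emph{truncated ring} is a finite dimensional commutative local $k$-algebra $(R,\m)$ in which $x^p=0$ for all $x\in\m$. For such a ring $S$, write $S\{y\}=S[y_1,\dots,y_n]/(y_1^p,\dots,y_n^p)$. A map from $S\{y\}$ to a truncated $S$-algebra is given by any tuple of elements of the maximal ideal. Hence any $n$ elements of $\m$ with independent $y$-linear parts can serve as the coordinates of $S\{y\}$.

Give $k\{x,y\}$ the Poisson bracket $f_xg_y-f_yg_x$, and let $\int f$ be the coefficient of $x^{p-1}y^{p-1}$ in $f$. Then $\g=\ker(\int)/k$ is the Hamiltonian Lie algebra $H(2;1)^{(2)}$. It is simple and restricted, and has dimension $23$ \cite[Chapter~4]{SF}. The form $\kappa(f,g)=\int fg$ is symmetric, invariant and nondegenerate. The operator $E=\frac12(x\p_x-1)$ is a derivation of $\g$. Checking on monomials gives
\begin{equation}\label{eq:euler}
\kappa(Ef,g)+\kappa(f,Eg)=\kappa(f,g).
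\end{equation}
Since $\g$ has no centre, $E$ extends to a derivation and coderivation of the restricted enveloping algebra $u(\g)$.

Let $G(R)$ be the group of group-like elements of $u(\g)\otimes R$. Choose a linear projection $\ell\colon u(\g)\to\g$ with $\ell(1)=0$. The dual of $u(\g)$ is a truncated polynomial ring on the coordinates of $\ell$ \cite[I.9.6]{Jan}. So $\ell\colon G(R)\to\g\otimes\m$ is a natural bijection. If $g\equiv1$ modulo an ideal $I$, then $g\equiv1+\ell(g)$ modulo $I^2$.

The adjoint action of $G(R)$ preserves $\kappa$. If $D$ is either $E$ or a derivation of $R$, then $(Dg)g^{-1}$ is primitive, and so lies in $\g\otimes R$.

\subsection{Connections}

Let $T$ be a space of finite CW type, with a finite set of base points that meets every component. We use singular simplices whose vertices are base points. A \emph{connection} over $R$ assigns an element $U(\gamma)\in G(R)$ to each $1$-simplex $\gamma$. Its curvature on a $2$-simplex is $F=U_{01}U_{12}U_{02}^{-1}$. The connection is \emph{flat modulo $I$} if $F\equiv1\bmod I$. Define cochains
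\[c=(EU)U^{-1},\qquad f=\ell(F),\]
with values in $\g\otimes\m$.

We twist the coboundary $\delta$ by $\Ad U$. For instance, $(\delta q)_{012}=q_{01}+\Ad(U_{01})q_{12}-q_{02}$. The cup product transports the value on the back face to the initial vertex, and then applies $\kappa$.

Suppose that $U$ is flat modulo $I$. The Leibniz rule then holds up to terms that are products of an element of $I$ with values of both cochains. Moreover, $c$ is a cocycle modulo $I$, and $f$ is the usual obstruction cocycle with values in $\g\otimes I/I^2$. If $U$ is changed modulo $I^2$ to $(1+\eta)U$, where $\eta$ takes values in $\g\otimes I$, then $f$ changes by $\delta\eta$.

The next lemma is standard deformation theory; compare \cite{GM}.

\begin{lemma}\label{lem:versal}
Let $\L\subset T$ be a finite subcomplex that contains the base points and has one in each of its components. Fix a flat connection on $\L$ over $S$. There are a ring $R=S\{y\}$, where $y$ gives coordinates on $H^1(T,\L;\g)$, an ideal $I\subset\m^2+\m_SR$, and an extension $U$ of the connection to $T$ that is flat modulo $I$, with the following properties.
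\begin{enumerate}[(i)]
\item Every flat extension over a truncated $S$-algebra $R'$ is induced from $U$ by an $S$-algebra map $R/I\to R'$.
\item For every nonzero functional $\lambda\colon I/\m I\to k$, the class $[\lambda f]\in H^2(T,\L;\g)$ is nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
Flat connections are representations of the fundamental groupoid, which is finitely presented. So flat extensions are represented by a truncated $S$-algebra, whose relative tangent space is $H^1(T,\L;\g)$. Let $R/I$ be a minimal presentation of this algebra, and lift the universal connection to $R$. This proves (i).

Suppose that $[\lambda f]=0$, and let $I'\subset I$ be the preimage of $\ker\lambda$. Then $U$ can be corrected away from $\L$ to be flat modulo $I'$. By (i) we obtain a section of $R/I'\to R/I$. The section is onto because $I\subset\m^2+\m_SR$. This is impossible, since $I'\ne I$.
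\end{proof}

\begin{lemma}\label{lem:derivative}
Let $U$ be flat modulo $I$, let $D$ be a derivation of $R$, and put $q=(DU)U^{-1}$. For every $3$-chain $z$,
\[D\ll c\cup f,z\rr\equiv\ll Eq\cup f+Ef\cup q,z\rr-\ll c\cup q,\p z\rr \mod \m I.\]
\end{lemma}

\begin{proof}
Differentiating the curvature gives
\[(DF)F^{-1}=q_{01}+\Ad(U_{01})q_{12}-\Ad(F)q_{02},\]
so $Df\equiv\delta q\bmod I$. The same formula for $E$, together with $c\equiv0\bmod\m$, gives $Ef\equiv\delta c\bmod\m I$. Also $Dc\equiv Eq\bmod\m$. The term in which $D$ falls on the transport lies in $\m I$. Thus $D(c\cup f)\equiv Eq\cup f+c\cup\delta q$. Finally, the Leibniz rule gives $c\cup\delta q\equiv\delta c\cup q-\delta(c\cup q)$.
\end{proof}

\subsection{The potential of a wall}

Let $Y$ be a compact $3$-manifold whose boundary is a connected surface $\Sigma$ with a based symplectic basis $\a_j,\b_j$, for $1\le j\le L$. Attach $L-1$ discs to $\Sigma$, along curves that separate its handles from one another. Call the result $\Sigma^+$, and put $Y^+=Y\cup\Sigma^+$.

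The loops $\a_j$ and $\b_j$ commute in $\Sigma^+$, and $[\Sigma]$ is the sum of the corresponding tori. So the fundamental class in $H_3(Y^+,\Sigma^+)$ is represented by a chain $z$ with
\[\p z=\sum_j\big([\a_j|\b_j]-[\b_j|\a_j]\big).\]
Here $[\a_j|\b_j]$ denotes a $2$-simplex in $\Sigma^+$ with first edge $\a_j$ and second edge $\b_j$. For any connection $U$ on $Y^+$, define
\[P(U)=\ll c\cup f,z\rr+\sum_j\kappa\big(c(\a_j),\Ad(U(\a_j))\,\ell(U(\b_j))\big).\]

\begin{lemma}\label{lem:lift}
Let $U$ and $U'$ be flat modulo $I$, congruent modulo $I$, and equal on the $\a_j$. Suppose that either $U(\b_j)\equiv1\bmod I$ for all $j$, or $U(\a_j)=1$ for all $j$. Then $P(U)\equiv P(U')\bmod I^2$.
\end{lemma}

\begin{proof}
Write $U'\equiv(1+\eta)U$, so that $\eta(\a_j)=0$. The first term of $P$ changes by
\[\ll c\cup\delta\eta,z\rr\equiv-\ll c\cup\eta,\p z\rr=-\sum_j\kappa\big(c(\a_j),\Ad(U(\a_j))\eta(\b_j)\big).\]
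Under the first hypothesis, the second term changes by the opposite amount. Under the second hypothesis, $c(\a_j)=0$ and neither term changes.
\end{proof}

Let $\L_Y$ be the wedge of the $\a_j$, together with the base points. Prescribe $\ell(U(\a_j))=a_j$, where $a=(a_j)$ is a tuple of $23L$ variables, and apply Lemma~\ref{lem:versal} to $(Y^+,\L_Y)$. We obtain $R=k\{a,y\}$, $I$ and $U$. The \emph{potential} of $Y$ is
\[P=P(U)\in k\{a,y\}.\]
Let $\fa=(a)$, and let $\fb$ be the ideal generated by the coordinates of the $\ell(U(\b_j))$. Let $q_i$ be the value of $\p U/\p y_i$ at the origin. The cocycles $q_i$ form a basis of $H^1(Y^+,\L_Y;\g)=H^1(Y,\L_Y;\g)$.

\begin{proposition}\label{prop:potential}
The potential has the following properties.
\begin{enumerate}[(i)]
\item $P\in\m^3+\fa\m$.
\item $\p P/\p y_i\equiv\ll Eq_i\cup f+Ef\cup q_i,z\rr\bmod \m I+\fa\fb$.
\item $\p P/\p a_j\equiv\Pi(U(\b_j))\bmod I+\fa$. Here $\Pi\colon G\to\g^*$ is a fixed system of coordinates, whose linear part is $g\mapsto\kappa(-,\ell(g))$.
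\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) holds because $I\subset\m^2+\fa$. For the other parts we apply Lemma~\ref{lem:derivative}. Its boundary term is
\[-\ll c\cup q,\p z\rr=\sum_j\kappa\big(c(\b_j),\Ad(U(\b_j))q(\a_j)\big)-\kappa\big(c(\a_j),\Ad(U(\a_j))q(\b_j)\big).\]

For $D=\p/\p y_i$ we have $q(\a_j)=0$ and $q(\b_j)\equiv D\ell(U(\b_j))\bmod\fb$. So the boundary term cancels the derivative of the second term of $P$, modulo $\fa\fb$. This proves (ii).

Now let $D$ differentiate $a_j$ in the direction $\xi\in\g$. Put $g=U(\b_j)$, and work modulo $I+\fa$. Then
\[DP\equiv\kappa\big((Eg)g^{-1},\Ad(g)\xi\big)+\kappa\big(E\xi,\ell(g)\big).\]
By \eqref{eq:euler}, the linear part of this function of $g$ is $\kappa(\xi,\ell(g))$.
\end{proof}

\section{The algebraic obstruction}\label{sec:alg}

Let $\HH$ be a finite bipartite graph, with left and right vertices of valence at most $11$. A vertex is \emph{complete} if it has valence $11$. Write $|\HH|$ for the number of vertices, and $i(\HH)$ for the number of incomplete ones.

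Suppose that each edge $e$ has tuples of variables $a_e,y_e$ and an element $P_e\in k\{a_e,y_e\}$ with no constant or linear term. Among the variables $a_e$ we distinguish $L\geq2$, denoted $a_{e,1},\dots,a_{e,L}$. Put $\fa_e=(a_e)$. Suppose also that each complete vertex $v$ has a truncated ring $S_v$, and a nonzero element $\omega_v$ of its socle.

\begin{definition}\label{def:ample}
An ideal $\fr_v\subset S_v[a_e:e\ni v]$ is \emph{ample} if, for every set $T$ of three or six edges at $v$, it contains a polynomial $\rho_T$ in the variables $a_e$, $e\in T$, with
\[\rho_T\equiv\omega_v\sum_{j=1}^L\prod_{e\in T}a_{e,j}\mod\sum_{e\in T}\fa_e^2.\]
\end{definition}

Put $S=\bigotimes S_v$ and $\Phi=\sum_eP_e\in S\{a,y\}$. Write $\p_a\Phi$ and $\p_y\Phi$ for the tuples of partial derivatives.

\begin{proposition}\label{prop:algebra}
Let an ample ideal $\fr_v$ be given at each complete vertex. Let $x^+,g^+,h^+$ be tuples in the maximal ideal of $S\{a,y\}$, and let $x^-,g^-,h^-$ be tuples in that of $S\{y\}$. Assume that $g^\pm$ and $h^\pm$ have length $r$, and that the following conditions hold.
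\begin{enumerate}[(i)]
\item The tuple $(a,x^+,x^-)$ is a system of coordinates over $S$.
\item $\Phi\equiv g^+\cdot h^+\bmod(x^+)$, and $\Phi\equiv g^-\cdot h^-\bmod(a,x^-)$.
\item If $v$ is a left vertex and $\rho\in\fr_v$, then $\rho(a)\in(\p_y\Phi,x^+,g^+)$.
\item If $v$ is a right vertex and $\rho\in\fr_v$, then $\rho(\p_a\Phi)\in(\p_y\Phi,a,x^-,g^-)$.
\end{enumerate}
Then $|\HH|\le C\,(r+i(\HH))$, where $C$ is an absolute constant.
\end{proposition}

The proof occupies the rest of this section.

\subsection{A vector and a covector}

Put $\OO=k[[\hbar]]$. For an edge $e$, let $\Omega_e$ be the space of differential forms in the $dy_e$ with coefficients in $k\{a_e,y_e\}\otimes\OO$. Give it the differential $\hbar d_y+d_yP_e\wedge$. Let $N_e$ be its homology modulo $\OO$-torsion, a free $\OO$-module of finite rank.

For each variable $a_s$ of $a_e$, the operators $a_s$ and $\nabla_s=\hbar\,\p/\p a_s+\p P_e/\p a_s$ are chain maps. The $\nabla_s$ commute with one another, and $[\nabla_s,a_t]=\hbar\delta_{st}$. These operators act on $N_e$, and from the right on its dual $N_e^*$. Define direct summands
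\[M_e=\bigcap_s\ker\nabla_s\subset N_e,\qquad M'_e=\bigcap_s\ker a_s\subset N_e^*.\]
For $v\in M_e$, $v'\in M'_e$ and multi-indices $\mu,\nu$, the commutation relations give
\begin{equation}\label{eq:vacuum}
\ll v'\nabla^\mu,a^\nu v\rr=\delta_{\mu\nu}\,\mu!\,\hbar^{|\mu|}\ll v',v\rr.
\end{equation}

Put $\Omega=S\otimes\bigotimes\Omega_e$, with differential $Q=\hbar d_y+d_y\Phi\wedge$. By the K\"unneth theorem, its homology modulo torsion is $S\otimes\bigotimes N_e$.

Let $\operatorname{ex}(t)=\sum_{n<p}t^n/n!$. For $g,h\in\m$ we have $(gh)^{p-1}d(gh)=0$. So $\operatorname{ex}(gh/\hbar)$ obeys the same differentiation rule as an exponential. With $d=d_a+d_y$, define
\[u^\pm=\prod_{i=1}^r\operatorname{ex}(\mp g_i^\pm h_i^\pm/\hbar)\ \bigwedge_i(x_i^\pm)^{p-1}dx_i^\pm .\]
The last factor is closed, and is killed by each $x_i^\pm$ and each $dx_i^\pm$. Hence (ii) gives
\[(\hbar d+d\Phi\wedge)u^+=0,\qquad(\hbar d_y-d_y\Phi|_{a=0}\wedge)u^-=0.\]

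Let $u$ be the part of $u^+$ that contains no $da$. The first equation says that $Qu=0$ and that each $\nabla_su$ is $Q$-exact. So the class of $u$ is a vector
\[\psi\in S\otimes\bigotimes M_e[\hbar^{-1}].\]
Let $\int$ denote the coefficient of $\bigwedge y_i^{p-1}dy_i$, which vanishes on exact forms. By the second equation, the functional $\zeta\mapsto\int u^-\wedge\zeta|_{a=0}$ kills $Q$-boundaries. It also kills multiples of $a$. So it defines a covector
\[\psi'\in S\otimes\bigotimes M'_e[\hbar^{-1}].\]

Write $\psi_0$ and $\psi'_0$ for the reductions modulo $\m_S$. By (i), the product of all the $(x_i^\pm)^{p-1}$ reduces to a generator of the socle of $k\{y\}$. The exponentials are $1$ modulo $\m$. Therefore
\begin{equation}\label{eq:unit}
\ll\psi'_0,\psi_0\rr\in k^\times .
\end{equation}

\begin{lemma}\label{lem:divisible}
If $\rho_1,\dots,\rho_n$ lie in the ideals of left vertices, then $\rho_1(a)\cdots\rho_n(a)\psi$ has $\hbar$-adic valuation at least $n/2-6r$. The same bound holds for $\psi'\rho_1(\nabla)\cdots\rho_n(\nabla)$, if the $\rho_i$ lie in the ideals of right vertices.
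\end{lemma}

\begin{proof}
Put $\fj=(x^+,g^+)$ in the first case, and $\fj=(a,x^-,g^-)$ in the second. Each operator $\rho_i(a)$ or $\rho_i(\nabla)$ is a chain map of the form $\sum_m\hbar^mD_m$, where $D_m$ is a differential operator of order at most $m$. By (iii) or (iv), $D_0$ is multiplication by $\phi\cdot\p_y\Phi+j$, for some vector field $\phi$ and some $j\in\fj$.

The graded commutator of $Q$ with contraction by $\phi$ equals $\phi\cdot\p_y\Phi$ plus $\hbar$ times a first order operator. So after a chain homotopy we may assume that $D_0\in\fj$. Then $D_0$ raises the $\fj$-adic order by one, and $D_m$ lowers it by at most $m$. The coefficient of $\hbar^m$ in a product of $n$ such operators therefore raises the order by at least $n-2m$.

Let $c$ be the length of $x^+$. In the first case, $u$ has $\fj$-adic order at least $c(p-1)$, and $\fj^{(c+r)(p-1)+1}=0$. In the second case, the functional kills $\fj^{r(p-1)+1}\Omega$. In both cases only terms with $n-2m\le r(p-1)=4r$ contribute. Since $u^\pm$ has a pole of order at most $4r$ in $\hbar$, the result follows.
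\end{proof}

\subsection{A subspace at each edge}

We omit the index $e$ for now, and use a bar for reduction modulo $\hbar$. The distinguished variables give maps
\[a_1,\dots,a_L\colon\ol M\to\ol N/\fa^2\ol M.\]
For $1\le s\le L$, define
\[F_s=\Big\{v\in\ol M: a_1v\in\sum_{2\le j\le s}a_j\ol M\Big\},\qquad
F^s=\Big\{v\in\ol M: a_1v\in\sum_{s<j\le L}a_j\ol M\Big\}.\]
The first filtration is increasing and the second is decreasing. Moreover $F_1=F^L$ and $F_L=F^1$. Put
\[W=\sum_sF_s\cap F^s\subset\ol M.\]
Define $F'_s$, $F'^s$ and $W'\subset\ol{M'}$ in the same way, using $\nabla$ in place of $a$.

\begin{lemma}\label{lem:orth}
The pairing $\ol{M'}\times\ol M\to k$ vanishes on $W'\times W$.
\end{lemma}

\begin{proof}
Let $v\in F_s\cap F^s$ and $v'\in F'_t\cap F'^t$. Suppose that $s\le t$; the other case is symmetric. Since $v\in F_s$ and $v'\in F'^t$, there are elements
\[\xi=\sum_{j\le s}a_jv_j+\cdots\in\hbar N,\qquad \xi'=v'_1\nabla_1+\sum_{j>t}v'_j\nabla_j+\cdots\in\hbar N^*.\]
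Here $v_j\in M$ and $v'_j\in M'$, the vectors $v_1$ and $v_1'$ lift $v$ and $v'$, and the dots stand for terms of degree at least two in $a$ or $\nabla$. By \eqref{eq:vacuum},
\[0\equiv\ll\xi',\xi\rr\equiv\hbar\ll v_1',v_1\rr\mod\hbar^2.\qedhere\]
\end{proof}

Any two filtrations of a vector space are split by a common basis. Choose such a basis of each $\ol M_e$ and each $\ol{M'_e}$, and lift these to $\OO$-bases. Call a basis vector \emph{live} if it does not reduce into $W$, respectively $W'$.

Let $v$ be a complete left vertex. A functional on $S_v\otimes\bigotimes_{e\ni v}M_e$ is \emph{small} if it is a sum of restrictions of functionals of the forms $\theta\circ\rho(a)$ and $\hbar\theta$. Here $\rho\in\fr_v$, and $\theta$ is an $(S_v\otimes\OO)$-linear functional on $S_v\otimes\bigotimes_{e\ni v}N_e$. The definition at a right vertex is analogous.

\begin{lemma}\label{lem:six}
Choose a basis vector at each edge of a complete vertex $v$, and let $\chi$ be the product of the corresponding coordinate functionals. If at least six of the vectors are live, then $\omega_v\chi$ is small.
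\end{lemma}

\begin{proof}
We treat a left vertex; the proof on the right is identical. We may work modulo $\hbar$. For a basis vector $b$, define $\tau,\sigma\in\{1,\dots,L+1\}$ by
\[b\in F_s\iff s\ge\tau,\qquad b\in F^s\iff s<\sigma.\]
If $b$ is live, then $\sigma\le\tau$. Also $\tau\geq2$ and $\sigma\le L$, because $F_1=F^L\subset W$.

Number six live vectors $b_1,\dots,b_6$ so that $\sigma_1\le\dots\le\sigma_6$, and put $s=\max(2,\sigma_3)$. Then $b_1,b_2,b_3$ do not lie in $F^s$, and $b_4,b_5,b_6$ do not lie in $F_{s-1}$. The coordinate functional $b_i^*$ therefore vanishes on $F^s$ for $i\le3$, and on $F_{s-1}$ for $i\geq4$. So there are functionals $\xi_i$ on the spaces $\ol N/\fa^2\ol M$ with $\xi_ia_1=b_i^*$ and
\[\xi_ia_j=0\quad\text{if }\ i\le3\text{ and }j>s,\qquad\text{or if }\ i\ge4\text{ and }2\le j<s.\]

Take $T=\{1,2,4\}$ and $T'=\{3,5,6\}$. Put
\[\lambda=\bigotimes_{i\in T}b_i^*,\qquad\mu=\bigotimes_{i\in T}\xi_ia_s,\]
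and define $\lambda',\mu'$ in the same way for $T'$. Apply the $\xi_i$ to the polynomials $\rho_T$, $\rho_{T'}$ and $\rho_{T\cup T'}$ of Definition~\ref{def:ample}. Only the terms $j=1$ and $j=s$ survive. We obtain $\omega_v$ times the functionals
\[\lambda+\mu,\qquad\lambda'+\mu',\qquad\lambda\otimes\lambda'+\mu\otimes\mu'.\]
Each of these, multiplied by $\omega_v$ and tensored with any functional on the remaining edges at $v$, is small. The lemma follows from the identity
\[2\lambda\otimes\lambda'=(\lambda\otimes\lambda'+\mu\otimes\mu')+(\lambda+\mu)\otimes\lambda'-\mu\otimes(\lambda'+\mu').\qedhere\]
\end{proof}

For $JJ^{-1}$ the corresponding functionals would be $\lambda-\mu$, $\lambda'-\mu'$ and $\lambda\otimes\lambda'-\mu\otimes\mu'$. These do not generate $\lambda\otimes\lambda'$. So the last identity is the point at which we use that all the copies of $J$ have the same sign.

\begin{proof}[Proof of Proposition~\ref{prop:algebra}]
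Let $\mathbf b$ be a tensor product of basis vectors of the $M_e$. Let $n(\mathbf b)$ be the number of complete left vertices at which it has at least six live factors.

Distinct left vertices have no edge in common. So by Lemma~\ref{lem:divisible}, a product of small functionals at $n$ of them, tensored with any functional on the other edges, has valuation at least $n/2-6r$ on $\psi$. Apply this to the functionals of Lemma~\ref{lem:six}, and multiply by the remaining $\omega_v$. Multiplication by $\prod\omega_v$ identifies $S/\m_S$ with a line in $S$. It follows that the coefficient of $\mathbf b$ in $\psi_0$ has valuation at least $n(\mathbf b)/2-6r$. The analogous statement holds for the coefficient of $\mathbf b'$ in $\psi'_0$.

Let $d$ be the number of edges at which neither $\mathbf b$ nor $\mathbf b'$ is live. By Lemma~\ref{lem:orth}, $\hbar^d$ divides $\ll\mathbf b',\mathbf b\rr$. So \eqref{eq:unit} implies that some pair $\mathbf b,\mathbf b'$ satisfies
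\[\tfrac12 n(\mathbf b)+\tfrac12n(\mathbf b')+d\le12r.\]
Each edge not counted by $d$ is live at one of its ends. Counting edges gives
\[\tfrac{11}2\big(|\HH|-i(\HH)\big)\le d+5|\HH|+11\big(n(\mathbf b)+n(\mathbf b')+i(\HH)\big).\]
Since $11/2>5$, this proves the proposition.
\end{proof}

\section{A linear bound for the second Betti number}\label{sec:walls}

Fix $L\ge2$, and let $\HH$ be a finite connected subgraph of a covering space of $\GG$. The surfaces and curves of Section~\ref{sec:powers} lift to the thickened cover. So $\p\nu\HH$ contains a surface $\Sigma_e$ for each edge, and a set of conjugating and relation curves for each complete vertex.

\begin{theorem}\label{thm:linear}
Let $V$ be a closed $4$-manifold that contains $\nu\HH$, such that the projection $\nu\HH\to\HH$ extends over $V$. Suppose that the curves at the complete vertices bound disjoint discs in the exterior of $\nu\HH$, and that these discs induce the zero framing on the conjugating curves. Then
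\[|\HH|\le C'\big(b_2(V;k)+i(\HH)\big),\]
where $C'$ is an absolute constant.
\end{theorem}

We prove this by constructing the data of Proposition~\ref{prop:algebra}. Put $b=b_2(V;k)$.

\subsection{Cutting along walls}

Let $X'$ be the exterior of $\nu\HH$. Let $X\subset X'$ be the exterior of the discs for the conjugating curves.

Homotope the map $X'\to\HH$ so that, on the boundary, the preimage of the midpoint of $e$ is $\Sigma_e$, and each curve maps to its vertex. The discs are disjoint and embedded, and $\HH$ is aspherical. So we may also arrange that a neighbourhood of each disc maps to a vertex.

By transversality, the preimage of the midpoint of $e$ is then a $3$-manifold $Y_e\subset X$ with boundary $\Sigma_e$. The union $Y=\bigsqcup Y_e$ cuts $X$ into a left part $A$ and a right part $B$. These need not be connected. Each relation curve is null-homotopic in the part that contains it.

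Write $\p A=Y\cup K_A$ and $\p B=Y\cup K_B$, and orient $Y$ as part of $\p A$. A component of $K_A$ has free fundamental group. A basis consists of the $\a_{e,j}$ and the meridians of the conjugating curves, and the $\b_{e,j}$ are null-homotopic there. In $K_B$ the roles of $\a$ and $\b$ are exchanged. We reverse all the $\b_{e,j}$ for a given $e$, if necessary, to match the orientation of $Y_e$. This changes the leading term of a word \eqref{eq:product} only by an overall sign.

Embed $\HH$ in $\p X$ so that it meets each $\Sigma_e$ in one point, and base the curves of $\Sigma_e$ at that point. Define three subcomplexes.
\begin{itemize}
\item $\L_Y$ is the union of the loops $\a_{e,j}$.
\item $\L_A$ is the union of $\L_Y$, the left half edges of $\HH$, and the based meridians of the left conjugating curves.
\item $\L_B$ is the analogous union on the right, together with discs in $K_B$ bounded by the $\a_{e,j}$.
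\end{itemize}
Add isolated base points so that every component of $Y$, $A$ and $B$ is met.

The retraction shows that $H^1(V)\to H^1(\HH)$ is onto. So duality and the exact sequence of $(V,X')$ give $b_2(X';k)=b$. By excision,
\[H^2(X,\L_A\cup\L_B)\cong H^2(X',\HH)\cong H^2(X').\]
The Mayer--Vietoris sequence now gives
\begin{align}
&\dim\operatorname{coker}\big(H^1(A,\L_A)\oplus H^1(B,\L_B)\to H^1(Y,\L_Y)\big)\le b,\label{eq:mv1}\\
&\dim\ker\big(H^2(A,\L_A)\oplus H^2(B,\L_B)\to H^2(Y,\L_Y)\big)\le b.\label{eq:mv2}
\end{align}

\subsection{The two graphs}

Let $P_e\in k\{a_e,y_e\}$ be the potential of $Y_e$, and let $U_e$ be the connection used to define it. Put $\Phi=\sum P_e$. For a complete vertex $v$, let $S_v$ be the coordinate ring of a product of copies of $G$, one for each conjugating curve $u$ at $v$. Write $s_u\in G(S_v)$ for the tautological elements, and put $S=\bigotimes S_v$.

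On $\L_A$ and $\L_B$, prescribe the holonomy $s_u$ on each meridian and $1$ on the half edges. On the $\a$-loops, prescribe the holonomy with coordinates $a$ in the case of $A$. In the case of $B$, prescribe the trivial connection on the discs. Lemma~\ref{lem:versal} gives
\[R_A=S\{a,t\}\supset I_A,\qquad R_B=S\{t'\}\supset I_B,\]
together with connections $U_A$ and $U_B$. Because the groups of $K_A$ and $K_B$ are free on the bases described above, we can choose $U_A$ exactly flat on $K_A$, and $U_B$ exactly flat on $K_B$.

The inclusion $Y_e\to A$ extends to a map $(Y_e^+,\Sigma_e^+)\to(A,K_A)$. Lemma~\ref{lem:versal}(i) therefore gives an $S\{a\}$-algebra map
\[\varphi_A\colon S\{a,y\}\to R_A\]
with $\varphi_AU_e\equiv U_A\bmod I_A$ on each $Y_e^+$. Its derivative in $t$ at the origin is the restriction map on $H^1(-;\g)$. In the same way we obtain $\varphi_B\colon S\{a,y\}\to R_B$, with $\varphi_B(a)=0$.

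\begin{lemma}\label{lem:ideals}
We have $\varphi_A(\Phi)\in I_A^2$. The ideal $I_A$ is generated by $\varphi_A(\p_y\Phi)$ and at most $23b$ further elements. The same statements hold for $B$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:lift}, we may compute $\varphi_A(\Phi)$ modulo $I_A^2$ using $U_A$. The second term of each $P(U_A)$ vanishes, because $U_A(\b_{e,j})=1$. For $B$ it vanishes because $U_B(\a_{e,j})=1$. The sum of the first terms is the value of the relative cocycle $c\cup f\in C^3(A,K_A;I_A/I_A^2)$ on $[Y,\p Y]$. This class is zero in $H_3(A,K_A)$, which proves the first assertion.

The map $\varphi_A$ sends $\fb$ into $I_A$, and $\varphi_B$ sends $\fa$ to zero. So in both cases the error in Proposition~\ref{prop:potential}(ii) maps into $\m I_A$, respectively $\m I_B$. In that formula we may replace the curvature of $\varphi_AU_e$ by that of $U_A$. Indeed, they differ by $\delta\eta$, where $\eta$ vanishes on the $\a_{e,j}$. The cocycle $q_i$ also vanishes on these loops, so the resulting boundary terms are zero.

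Now $f$ is a cocycle relative to $K_A$, with untwisted coefficients in $\g\otimes I_A/\m I_A$. Graded commutativity and \eqref{eq:euler} give
\[\varphi_A(\p\Phi/\p y_i)\equiv\ll q_i\cup f,[Y,\p Y]\rr\mod\m I_A.\]
In particular these derivatives lie in $I_A$.

Let $\lambda$ be a functional on $I_A/\m I_A$ that kills all of them. The class $[\lambda f]\in H^2(Y,\p Y;\g)$ then pairs trivially with every class in $H^1(Y;\g)$ that vanishes on the $\a_{e,j}$. So its Poincar\'e dual is a combination of the $\a_{e,j}$. Equivalently, $[\lambda f]$ is the coboundary of the class on $\p Y$ dual to such a combination. That class vanishes on the $\a_{e,j}$, since they span a Lagrangian. Hence $[\lambda f]$ maps to zero in $H^2(Y,\L_Y;\g)$.

By Lemma~\ref{lem:versal}(ii) and \eqref{eq:mv2}, the functionals $\lambda$ form a space of dimension at most $23b$. Nakayama's lemma completes the proof.
\end{proof}

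Next we adjust $\varphi_A$. Put $v=\varphi_A(\p_y\Phi)$, and let $g$ be the tuple of further generators from Lemma~\ref{lem:ideals}. Then
\[\varphi_A(\Phi)=v^T\Theta v+g\cdot h,\]
for some matrix $\Theta$ and some tuple $h$ in $\m$. Replace $\varphi_A(y)$ by $\varphi_A(y)-\Theta v$. By Proposition~\ref{prop:potential}(i), the second order Taylor coefficients of $\Phi$ in $y$ lie in $\m$. So $v$ is multiplied by an invertible matrix. The displayed identity persists, with a new $\Theta$ whose entries lie in $\m$ times the square of the ideal of the old entries. After finitely many steps $\Theta=0$.

These changes do not affect $\varphi_A$ modulo $I_A$, nor its derivative in $t$ at the origin. We have arranged that
\begin{equation}\label{eq:graph}
\varphi_A(\Phi)=g\cdot h,\qquad I_A\subset\big(\varphi_A(\p_y\Phi),g\big).
\end{equation}
Make the same adjustment to $\varphi_B$.

By \eqref{eq:mv1}, the images of the two derivatives span the $y$-space up to codimension at most $23b$. Adjoin at most $23b$ variables to $t$, and add a linear combination of them to $\varphi_A(y)$ so as to supply the missing directions. Append these variables to $g$. Since $\Phi\in\m^2$, the statements \eqref{eq:graph} still hold, for a suitably enlarged tuple $h$ in $\m$.

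Finally, restrict the enlarged $t$-space and the $t'$-space to subspaces whose direct sum maps isomorphically onto the $y$-space. The resulting maps from $S\{a,y\}$ are onto. Their kernels are $(x^+)$ and $(a,x^-)$, where $(a,x^+,x^-)$ is a system of coordinates. Lift the tuples $g$ and $h$ to obtain $g^\pm$ and $h^\pm$, padding with zeros. Conditions (i) and (ii) of Proposition~\ref{prop:algebra} now hold, with $r=46b$.

\subsection{The relations}

At a complete left vertex $v$, evaluate the words \eqref{eq:product} on the elements $s_u$ and on the elements of $G$ with coordinates $a$. Let $\fr_v$ be the ideal of the polynomial ring generated by the coordinates of the results, together with the $p$th powers of the variables. At a complete right vertex do the same, but evaluate the $\b$-loops on the elements whose $\Pi$-coordinates are $a$.

The relation curves are null-homotopic in $A$ or $B$. So on the left, $\rho(a)\in I_A$ for all $\rho\in\fr_v$. On the right, Proposition~\ref{prop:potential}(iii) gives $\varphi_B(\rho(\p_a\Phi))\in I_B$. Together with \eqref{eq:graph}, this proves conditions (iii) and (iv) of Proposition~\ref{prop:algebra}.

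It remains to show that $\fr_v$ is ample. Fix a basis of $\g$, and distinguish the first coordinate of each of the $L$ vectors that make up $a_e$. Let $X_{e,j}$ denote the $j$th of these vectors. On the right, we regard it as $\g$-valued by using $\kappa$. Modulo $\sum\fa_e^2$, the word \eqref{eq:product} evaluates to
\begin{equation}\label{eq:linearised}
1\pm\sum_j\big[\Ad(s_{u_1})X_{e_1,j},\big[\Ad(s_{u_2})X_{e_2,j},\dots,\Ad(s_{u_d})X_{e_d,j}\big]\dots\big].
\end{equation}

Since $\g$ is simple, $u(\g)\to\End(\g)$ is onto by Burnside's theorem. So the $23^2$ matrix coefficients of $\Ad$ are linearly independent functions on $G$. Evaluate them on the $23^2$ elements $s_u$ with $u\in U_i$. The resulting square matrix has nonzero determinant in the coordinate ring of $G^{U_i}$, because the determinant is the antisymmetrisation of a tensor product of independent vectors.

Let $\omega_i$ generate the socle of that ring. It is a multiple of every nonzero element, and in particular of the determinant. By Cramer's rule, for every $\theta\in\End(\g)$ the matrix $\omega_i\theta$ is a linear combination of the $\Ad(s_u)$ with $u\in U_i$.

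Choose $\xi_1,\dots,\xi_d\in\g$ with nonzero iterated bracket, and let $\theta_i$ send a vector to its distinguished coordinate times $\xi_i$. Take the corresponding combination of the bracket terms in \eqref{eq:linearised}, and then take a suitable coordinate. When $d=3$, multiply also by $\omega_4\omega_5\omega_6$. This gives the polynomial required by Definition~\ref{def:ample}, with $\omega_v=\omega_1\cdots\omega_6$.

Proposition~\ref{prop:algebra} now applies, and Theorem~\ref{thm:linear} follows. \qed

\section{Walls in covers of a slice disc exterior}\label{sec:covers}

In this section we prove Theorem~\ref{thm:J}. The properties of $\wh J$ were established in Lemma~\ref{lem:gropes}. If the closure of $J^L$ is slice in a $\Z/p$-homology ball, then so are the closures of $J^{-L}$ and $J^{2L}$. So suppose, for a contradiction, that the closure of $J^L$ is slice in such a ball for some $L\ge2$.

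Let $X$ be the exterior of the discs for the ten dividing components only. Then $\p X=\p\nu\GG$, and we form the closed manifold
\[Z=X\cup\nu\GG.\]
The other components bound disjoint zero framed discs in $X$. By Alexander duality,
\begin{equation}\label{eq:acyclic}
H_n(Z,\GG;k)=0\quad\text{for }n\le2.
\end{equation}

\subsection{Results from group theory}

Recall that a group $\Gamma$ is \emph{RFRS} if it has a chain $\Gamma=\Gamma_0\supset\Gamma_1\supset\cdots$ of finite index normal subgroups, with trivial intersection, such that $\Gamma_{i+1}$ contains the kernel of $\Gamma_i\to H_1(\Gamma_i;\mathbb Q)$. We will use the following five results.

\begin{enumerate}[(G1)]
\item Suppose that $\Gamma$ has a chain of normal subgroups with trivial intersection and poly-$\Z$ quotients. Then $k\Gamma$ has a Hughes-free division ring of fractions $\DD_\Gamma$. The rank of a matrix over $\DD_\Gamma$ is the limit of its ranks over the Ore fields of the quotients, and is at least the rank of its augmentation \cite[Theorem~1.2, Corollary~1.3]{JZ}.
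\item For $H\le\Gamma$, the division closure of $kH$ in $\DD_\Gamma$ is $\DD_H$, and coset representatives are linearly independent over it \cite{Gra}. Consequently $\DD_\Gamma=\DD_H\otimes_{kH}k\Gamma$ if $H$ has finite index. If $N$ is the kernel of an epimorphism $H\to\Z$, then $\DD_H$ embeds in the skew Laurent series field $\DD_N((t))$.
\item Let $\Gamma$ be finitely generated and RFRS. Let $C$ be a finite free $k\Gamma$-complex with $H_n(\DD_\Gamma\otimes C)=0$ for $n\le2$. There are a finite index subgroup $H$, and an open subset of $H^1(H;\R)$ whose closure contains $H^1(\Gamma;\R)$, such that for each $\phi$ in this subset the homology of $C$ over the Novikov ring of $(kH,\phi)$ vanishes in degrees $n\le2$ \cite[Theorem~5.2]{Kie}, \cite[Theorem~5.2]{Fis}.
\item Let $F_0$ be a subgroup of a finitely generated torsion free group $N_0$. Suppose that the left ideal of $kN_0$ generated by the augmentation ideal of $F_0$ is a direct summand of the augmentation ideal of $N_0$. Then $F_0$ is a free factor of $N_0$ \cite{Dun}, \cite[Theorem~IV.6.3]{DD}.
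\item Every homomorphism from a given finitely generated group to a free group factors through one of finitely many limit groups. Limit groups are built from finitely generated free, free abelian and surface groups by finitely many amalgams and HNN extensions over trivial or infinite cyclic groups \cite{KM,Sel}.
\end{enumerate}

\begin{lemma}\label{lem:bordism}
For each closed $3$-manifold $C$ there is a constant $b(C)$ such that every map from $C$ to a graph extends over a compact $4$-manifold $W$ with $\p W=C$ and $b_2(W;k)\le b(C)$.
\end{lemma}

\begin{proof}
We may assume that $C$ is connected. Let $\L$ be one of the finitely many limit groups from (G5). By Mayer--Vietoris, $\Omega_3(B\L)=H_3(\L;\Z)$ is generated by $3$-tori. Fix a bordism over $B\L$ from $C$ to a union of $3$-tori. A map from $T^3$ to a graph factors up to homotopy through a circle, so it extends over some $T^2\times D^2$. Gluing these on gives the lemma.
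\end{proof}

\subsection{An infinite cyclic cover}

Put $\pi_0=\pi=\pi_1(Z)$, and define
\[\pi_{i+1}=[\pi_i,\pi_i]\pi_i^p,\qquad\Gamma=\pi\Big/\bigcap_i\pi_i.\]
The group ring over $k$ of a finite $p$-group is filtered by trivial modules. So \eqref{eq:acyclic} holds in the cover corresponding to each $\pi_i$. Hence that cover has $H_2(-;k)=0$, and $H_1(\pi_i;\Z)$ has no $p$-torsion.

Let $K_i$ be the kernel of $\pi_i\to H_1(\pi_i;\mathbb Q)$. It follows that $\bigcap_j\pi_j\subset K_i\subset\pi_{i+1}$, and thus $\Gamma$ is RFRS. The quotients $\pi/K_i$ are poly-$\Z$, since $K_i/K_{i+1}$ is finitely generated and free abelian. They are also residually finite $p$-groups. By (G1) and \eqref{eq:acyclic},
\[H_n(Z,\GG;\DD_\Gamma)=0\quad\text{for }n\le2.\]
Let $\wt Z$ be the $\Gamma$-cover of $Z$.

\begin{lemma}\label{lem:cycles}
Every $1$-cycle in $\wt Z$ is zero in $H_1(Z;\DD_\Gamma)$.
\end{lemma}

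\begin{proof}
It is enough to consider a loop $\gamma\in\bigcap\pi_j$. By the rank formula in (G1), it suffices to show that $\gamma$ is a boundary over the Ore field of each $k[\pi/K_i]$. If it is not, then some derivation from $\pi$ to that field is nonzero on $\gamma$. After clearing denominators, the derivation takes values in $k[\pi/K_i]$. It remains nonzero on $\gamma$ with values in $kP$, for some finite $p$-quotient $P$ of $\pi/K_i$. So $\gamma$ survives under a homomorphism $\pi\to kP\rtimes P$. The image is a finite $p$-group, which is a contradiction.
\end{proof}

The map $H_1(\GG;\DD_\Gamma)\to H_1(Z;\DD_\Gamma)$ is injective. So Lemma~\ref{lem:cycles} shows that the preimage $\wt\GG\subset\wt Z$ is a forest. In other words, $F=\pi_1(\GG)$ embeds in $\Gamma$.

Apply (G3) to the chain complex of $(Z,\GG)$. Since $H^1(\Gamma;\R)\cong H^1(F;\R)$, we can choose an epimorphism $\phi\colon H\to\Z$ that is nonzero on $F\cap H$ and whose Novikov homology vanishes in degrees at most two. Put $N=\ker\phi$, and choose $t\in H$ with $\phi(t)=1$. The Novikov ring is $kN((t))$.

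Let $Z_\infty=\wt Z/N$. This is an infinite cyclic cover of the closed manifold $\wt Z/H$. Changing coefficients to $k((t))$ shows that the second homology of $Z_\infty$, relative to the preimage of $\GG$, is a finitely generated torsion $k[t^{\pm1}]$-module. Hence
\begin{equation}\label{eq:finite}
b_2(Z_\infty;k)<\infty.
\end{equation}

Let $\GG_\infty\subset Z_\infty$ be the component of the preimage of $\GG$ that corresponds to $F\cap N$. It is preserved by a nonzero power of $t$, with finite quotient.

\begin{lemma}\label{lem:retract}
Let $\HH\subset\GG_\infty$ be a finite connected subgraph, and let $Z'\subset Z_\infty$ be a compact submanifold containing $\nu\HH$. Then the projection $\nu\HH\to\HH$ extends over $Z'$.
\end{lemma}

\begin{proof}
Put $F_0=\pi_1(\HH)\le N$. We first show that every derivation $F_0\to kN$ extends to $N$. Represent the derivation by an $N$-equivariant $1$-cochain $\xi$ on $\wt\GG$, supported on the preimage of $\HH$. The formula
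\[\wh\xi(\sigma)=\sum_jt^j\xi(t^{-j}\sigma)\]
is a finite sum, and defines an $H$-equivariant cochain with values in $kH$.

The relative Novikov complex is contractible through degree two. So $\wh\xi$ extends to an $H$-equivariant cocycle on $\wt Z$ with values in $kN((t))$. By (G2), both $kN((t))$ and $\DD_H$ lie in $\DD_N((t))$. So by (G2) and Lemma~\ref{lem:cycles}, the cocycle vanishes on all cycles of $\wt Z$. Its coefficient of $t^0$ is an $N$-equivariant extension of $\xi$ that also vanishes on cycles. This gives the required derivation of $N$.

Now let $N_0\le N$ be the image of the fundamental group of a compact connected submanifold that contains $Z'$. Extend the Fox derivatives of $F_0$ to $N$, restrict them to $N_0$, and project from $kN$ to $kN_0$. The resulting derivations split the inclusion of ideals in (G4). So $F_0$ is a free factor of $N_0$, and in particular a retract. Since $\HH$ is aspherical, the lemma follows.
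\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:J}]
By the periodicity of $\GG_\infty$, there are finite connected subgraphs $\HH_n\subset\GG_\infty$ with $|\HH_n|\to\infty$ and with $i(\HH_n)$ bounded. For instance, take unions of consecutive translates of one large connected subgraph. The discs in $X$ lift to disjoint discs in $Z_\infty$, bounded by the curves at the complete vertices of $\HH_n$.

Choose a closed $3$-manifold $C\subset\wt Z/H$ dual to $\phi$. Let $Z_n\subset Z_\infty$ be the compact region between two lifts of $C$, chosen so far apart that $Z_n$ contains $\nu\HH_n$ and these discs in its interior. By \eqref{eq:finite} and Mayer--Vietoris, $b_2(Z_n;k)$ is bounded independently of $n$.

Lemma~\ref{lem:retract} gives a map $Z_n\to\HH_n$. By Lemma~\ref{lem:bordism}, we can cap off both copies of $C$ over $\HH_n$ using $4$-manifolds of bounded second Betti number. We obtain closed manifolds $V_n$ that satisfy the hypotheses of Theorem~\ref{thm:linear}, with $b_2(V_n;k)$ bounded. That theorem says that $|\HH_n|$ is bounded, which is a contradiction.
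\end{proof}

\section{String links with two strands}\label{sec:two}

We pass from $J$ to string links with two strands using covering links, a method that goes back to Cochran and Orr \cite{CO}; see also \cite{CK}. It is enough to prove Theorem~\ref{thm:main} for $m=2$, since we can then add trivial strands.

Let $m_0$ be the number of strands of $J$. For $i\ge1$, put
\[T_i=\{2^s: im_0\le s<(i+1)m_0\}.\]
A nonzero integer is a difference of two powers of $2$ in at most one way. Therefore
\begin{equation}\label{eq:sidon}
|(T_{i'}+j)\cap T_i|\le1\quad\text{unless }(i',j)=(i,0).
\end{equation}

Start with the trivial string link over two points $0,x\in D^2$. Let $x_j$, for $j\in\Z$, be the lifts of $x$ to the universal cover of $D^2\sm\{0\}$. In that cover, choose an embedded star whose legs end at the points $x_j$ with $j\in T_i$, and which misses the other lifts. Identify a thin disc neighbourhood of the star with the marked disc of $J$.

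Place the star at height $1/2$, and perturb its height so that it projects injectively to $D^2\times[0,1]$. A thin neighbourhood of the image is a ball that misses the first strand and meets the second in $m_0$ trivial arcs. Define $J_i$ by replacing these arcs with $J$, using the chosen identification.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The link $\wh{J_i}$ is obtained from the split union of a two component unlink and $\wh J$ by banding each component of $\wh J$ to the second component. So (a) follows from Lemma~\ref{lem:gropes}.

For (b), let $\sigma$ be a word with slice closure, in which $J_i$ has exponent sum $L$. Choose a power $n$ of $5$ that is large enough for two purposes: the stars of the finitely many letters that occur embed in the $n$-fold cyclic cover of $D^2\sm\{0\}$, and \eqref{eq:sidon} holds modulo $n$ for these letters.

The first component of $\wh\sigma$ is unknotted. The $n$-fold cover of $D^4$ branched along its slice disc is a $\Z/5$-homology ball \cite[Lemma~2]{CG}, with boundary $S^3$. The lifts of the second component bound disjoint discs in this ball. Consider the sublink formed by the lifts that correspond to the $x_j$ with $j\in T_i$.

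Each letter $J_{i'}^{\pm1}$ contributes $n$ lifted balls. By \eqref{eq:sidon}, each of these balls meets the sublink in at most one arc, except for one ball in each letter $J_i^{\pm1}$. A ball that meets the sublink in one arc contributes a local slice knot, which we remove by a concordance. Each exceptional ball contributes a copy of $J^{\pm1}$, by construction. So the sublink is concordant to the closure of $J^L$. Theorem~\ref{thm:J} now gives $L=0$.

A word that is trivial in $\mathcal C(2)$ has slice closure. So the exponent sums are well defined on the subgroup generated by the $J_i$, and they identify its abelianisation with $\Z^\infty$.

For (c), suppose that $\wh{J_i}$ and $\wh{J_{i'}}$ are concordant, with $i\ne i'$. Take the same branched cover along the first annulus. This is a $\Z/5$-homology cobordism from $S^3$ to $S^3$. In it, the sublink indexed by $T_i$ at one end is concordant to the sublink indexed by a translate of $T_i$ at the other. The former is concordant to $\wh J$, and the latter is slice by \eqref{eq:sidon}. This contradicts Theorem~\ref{thm:J}, and completes the proof of Theorem~\ref{thm:main}.
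\end{proof}

\end{document}
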